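# Gaussian cocycles are coboundaries or ergodic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Lemańczyk, Lesigne and Skrenty that a Gaussian cocycle over an ergodic Gaussian automorphism is either a coboundary or ergodic. The statement holds for every compactly generated locally compact group, and we determine exactly for which groups it holds. The same method answers a question of Arano, Isono and Marrakchi: if an affine isometric action has mixing linear part and no fixed point, its nonsingular Gaussian actions are of type III₁ for all parameters below the dissipativity threshold.

## 1. Introduction

### Setting

Throughout, $G$ is a locally compact second countable group and $\pi$ is a continuous orthogonal representation of $G$ on a separable real Hilbert space $H$. Let $c:G\to H$ be a continuous cocycle, $c_{gh}=c_g+\pi(g)c_h$, and let $\alpha_g\xi=\pi(g)\xi+c_g$ be the associated affine isometric action. The cocycle is a coboundary if and only if it is bounded, if and only if $\alpha$ has a fixed point. We call $\alpha$ *proper* if the sets
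$$G(r)=\{g:\|c_g\|\le r\}$$
are compact. Put $a_g=c_{g^{-1}}$, so that $\|a_g\|=\|c_g\|$ and $\|a_g-a_h\|=\|c_{gh^{-1}}\|$.

Let $(X,\mu)$ be the Gaussian space of $H$. It is generated by centered Gaussian variables $x\mapsto\langle x,\xi\rangle$ of variance $\|\xi\|^2$, linear in $\xi\in H$, and it carries the probability measure preserving (pmp) Gaussian action $\hat\pi$. The *Gaussian skew product* is the measure preserving action
$$\beta_g(x,s)=\bigl(\hat\pi(g)x,\ s+\langle x,a_g\rangle\bigr)\qquad\text{on }(Z,m)=(X\times\mathbb R,\ \mu\times\mathrm{Leb}).$$

The representation $\pi$ is *weakly mixing* if it has no nonzero finite-dimensional subrepresentation, and *mixing* if its coefficients vanish at infinity. An action is *weakly mixing* if its product with every ergodic pmp action is ergodic. It is classical that weak mixing of $\pi$, ergodicity of $\hat\pi$ and weak mixing of $\hat\pi$ are equivalent.

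### The conjecture on Gaussian cocycles

Let $T$ be an ergodic Gaussian automorphism and let $f$ belong to its first chaos. Lemańczyk, Lesigne and Skrenty [LLS] conjectured that either $f$ is a coboundary or $T_f(x,s)=(Tx,s+f(x))$ is ergodic. They proved the analogue for the circle-valued cocycles $e^{i\theta f}$. The best general results I know are these.

* Danilenko and Lemańczyk [DL, Theorem 0.1] proved the conjecture for mildly mixing $T$. They left the rigid case open [DL, Conjecture II].
* Independently, Marrakchi and Vaes [MV, Theorem 9.1] obtained this case and studied the conjecture for countable groups. They proved it when $\pi$ has stable spectral gap, and when $\pi$ is mixing and $G$ has an element of infinite order. They also treated subrepresentations of multiples of the regular representation when $G$ is not locally finite.
* The generalized conjecture fails for infinite locally finite groups [MV, Proposition 9.5].

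**Theorem A.** *Let $T$ be an ergodic Gaussian automorphism and let $f$ belong to its first chaos. Then either $f$ is a coboundary, or $T_f$ is weakly mixing and in particular ergodic.*

For general groups, define a *finite-index exhaustion* of $G$ to be a strictly increasing sequence of open subgroups $G_1<G_2<\cdots$ with union $G$ and $[G_{n+1}:G_n]<\infty$ for all $n$.

**Theorem B.** *Let $\pi$ be weakly mixing and suppose that $c$ is not a coboundary. Then $\beta$ is weakly mixing, unless $G$ has a finite-index exhaustion $(G_n)$ with $c$ bounded on every $G_n$. In particular, $\beta$ is weakly mixing if*

1. *$G$ is compactly generated, for example finitely generated; or*
2. *$\pi$ is mixing and $G$ is not an increasing union of compact open subgroups. For countable $G$, this means that $G$ is not locally finite.*

*Conversely, every group with a finite-index exhaustion has a weakly mixing $\pi$ and a non-coboundary $c$ for which $\beta$ is not ergodic.*

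So the generalized conjecture holds for $G$ if and only if $G$ has no finite-index exhaustion.

### The type of nonsingular Gaussian actions

Arano, Isono and Marrakchi [AIM] introduced the nonsingular actions $\hat\alpha^t_gx=\hat\pi(g)x+tc_g$ on $(X,\mu)$, for $t>0$. Their Radon–Nikodym cocycle, defined by $\mu(\hat\alpha^t_gE)=\int_E\omega_t(g,x)\,d\mu(x)$, is
$$\omega_t(g,x)=\exp\bigl(t\langle x,a_g\rangle-\tfrac12t^2\|c_g\|^2\bigr).\tag{1}$$
The Maharam extension is $M_t=X\times\mathbb R$ with the action $g(x,s)=(\hat\alpha^t_gx,\ s+\log\omega_t(g,x))$. The action $\hat\alpha^t$ is *weakly mixing of stable type III₁* exactly when $M_t$ is weakly mixing.

An action is *recurrent* if, for every nonnull set $E$ and every compact $K\subset G$, there is $g\notin K$ such that $gE\cap E$ is nonnull. We use three published results.

* **(R1)** [AIM, Theorem B] There is $t_{\rm diss}\in[0,\infty]$ such that $\hat\alpha^t$ is recurrent for $t<t_{\rm diss}$ and dissipative for $t>t_{\rm diss}$.
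* **(R2)** [AIM, Theorem C] If $\pi$ is mixing and $\alpha$ has no fixed point, then $\hat\alpha^t$ is weakly mixing for $t<t_{\rm diss}$.
* **(R3)** [MV, Theorem A] Suppose that $\alpha$ has no fixed point, and that $\pi(g_n)\to0$ weakly along a sequence with $\sup_n\|c_{g_n}\|<\infty$. Then $\hat\alpha^t$ is weakly mixing of stable type III₁ for all $t>0$.

After their Theorem C, the authors of [AIM] raise the question whether type III₀ can occur in (R2), and they predict type III₁ for all $t<t_{\rm diss}$. They prove this for discrete nonelementary groups of tree automorphisms and for evanescent actions. Under stable spectral gap they prove it for small $t$.

For proper actions of countable groups, [MV, Theorem B] gives type III for $t<t_{\rm diss}$, but does not exclude III₀. For isometry groups of proper metric spaces of negative type, with Poincaré exponent $\delta$, [MV, Theorem D] gives III₁ for $t<\sqrt\delta$. The critical parameter there lies in $[\sqrt{2\delta},2\sqrt{2\delta}]$. We prove the prediction in full.

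**Theorem C.** *Let $0<t<t_{\rm diss}$.*

1. *Suppose that $\alpha$ is proper, with no assumption on $\pi$. For every pmp action $G\curvearrowright Y_0$, every invariant function in $L^\infty(Y_0\times M_t)$ is independent of the real coordinate. In particular, $\hat\alpha^t$ is of type III₁ whenever it is ergodic.*
2. *If $\pi$ is mixing and $\alpha$ has no fixed point, then $\hat\alpha^t$ is weakly mixing of stable type III₁.*

Part 1 also removes the III₀ alternative from [MV, Theorem D]. We make no claim at $t=t_{\rm diss}$.

### Method

The key idea comes from Björklund, Kosloff and Vaes [BKV, §§4–5]. To show that invariant functions of a nonsingular Bernoulli action have extra symmetries, they replace ergodic theorems by $L^1$-contractive averages built from arbitrary probability measures on $G$. They choose these measures inside balls of the cocycle, so that a certain energy is small. Their energy has the kernel $e^{\kappa d^2}$, where $d$ is the Hilbert distance, and this requires very fast orbit growth. These averages were applied to Gaussian actions in [MV].

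We apply this strategy to test functions that are derivatives in the real coordinate. A Fourier computation, like Berman's for Gaussian local times [B], then gives the decaying kernel $(1+d)^{-3}$. With this kernel, averaging can fail only on sets of *linear* growth (§2). We classify the orbits of linear growth in §3, which gives Theorems A and B. For Theorem C, we let the averaging measure depend on a point of an auxiliary Maharam extension.

All actions are realized as Borel actions on standard spaces, by Mackey's point realization theorem. Explicit formulas hold for each $g$ almost everywhere. We use jointly measurable versions, so that they also hold for almost every pair $(g,x)$.

## 2. Averaging and thin sets

For a finitely supported probability measure $\eta$ on $H$, put
$$r(\eta)=\max\{1,\operatorname{diam}\operatorname{supp}\eta\},\qquad I(\eta)=\sum_{a,b}\frac{\eta(a)\eta(b)}{(1+\|a-b\|)^3}.$$
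For a finitely supported probability measure on $G$, these symbols refer to its image under $g\mapsto a_g$.

A *test function* is a function on $Z$ of the form
$$\psi(x,s)=e^{i\langle x,\xi\rangle}\chi'(s),\qquad \xi\in H,\ \chi\in C_c^\infty(\mathbb R).$$

**Lemma 1.** *For each test function $\psi$ there is $C_\psi<\infty$ with the following property. For every finitely supported probability measure $\eta$ on $G$ and all complex numbers $|\zeta_g|\le1$,*
$$\Bigl\|\sum_g\eta(g)\,\zeta_g\,\psi\circ\beta_g\Bigr\|_{L^1(m)}\le C_\psi\bigl(r(\eta)I(\eta)\bigr)^{1/3}.$$

*Proof.* Call the sum $\Psi$, and write $r=r(\eta)$, $I=I(\eta)$ and $\xi_g=\pi(g)^{-1}\xi$. The constants $C$ below depend only on $\psi$. We have
$$\psi\circ\beta_g(x,s)=e^{i\langle x,\xi_g\rangle}\chi'(s+\langle x,a_g\rangle).$$
Plancherel's formula in $s$, followed by Gaussian integration in $x$, gives
$$\langle\psi\circ\beta_g,\psi\circ\beta_h\rangle_{L^2(m)}=\frac1{2\pi}\int_{\mathbb R}\theta^2|\hat\chi(\theta)|^2\exp\bigl(-\tfrac12\|\xi_g-\xi_h+\theta(a_g-a_h)\|^2\bigr)\,d\theta .$$
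Put $d=\|a_g-a_h\|$. Since $\|p+q\|^2\ge\frac12\|q\|^2-\|p\|^2$, the exponential is at most $e^{2\|\xi\|^2}e^{-\theta^2d^2/4}$. The integral is therefore bounded both by $C$ and by $Cd^{-3}$. Hence
$$\|\Psi\|_2^2\le CI.$$

Fix $g_0\in\operatorname{supp}\eta$ and $M>0$. The set $S=\{(x,s):|s+\langle x,a_{g_0}\rangle|\le M\}$ has measure $2M$. By Cauchy–Schwarz,
$$\int_S|\Psi|\,dm\le C\sqrt{MI}.$$
For $g\in\operatorname{supp}\eta$, substitute $\sigma=s+\langle x,a_g\rangle$ and use Markov's inequality:
$$\int_{Z\setminus S}|\psi\circ\beta_g|\,dm=\int|\chi'(\sigma)|\;\mu\{x:|\sigma+\langle x,a_{g_0}-a_g\rangle|>M\}\,d\sigma\le\int|\chi'(\sigma)|\frac{|\sigma|+r}{M}\,d\sigma\le\frac{Cr}M.$$
Thus $\|\Psi\|_1\le C(\sqrt{MI}+r/M)$. Take $M=r\,(rI)^{-1/3}$. ∎

**Proposition 2.** *Let $G\curvearrowright Y$ be a nonsingular action. Suppose that some $F\in L^\infty(Y\times Z)$ is invariant under the diagonal action and is not independent of the real coordinate of $Z$. Then there are $C<\infty$ and a bounded Borel function $\varphi$ on $Y$, not almost everywhere zero, such that*
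$$\sum_g\eta(g)\,|\varphi(gy)|\le C\bigl(r(\eta)I(\eta)\bigr)^{1/3}\tag{2}$$
*for every $y\in Y$ and every finitely supported probability measure $\eta$ on $G$.*

*Proof.* Assume $|F|\le1$. View $F$ as a Borel map $y\mapsto F_y$ into the weak\* compact unit ball of $L^\infty(Z)$. For each $g$ we have $F_{gy}\circ\beta_g=F_y$ for almost every $y$. An almost everywhere equivariant map agrees almost everywhere with a strictly equivariant map on an invariant conull Borel set [Z, Proposition B.5]. Setting $F_y=0$ off that set, we may assume the identity for all $g$ and $y$.

For a test function $\psi$, put $\varphi(y)=\int F_y\,\psi\,dm$. The functions $e^{i\langle x,\xi\rangle}$ are total in $L^2(\mu)$, and the derivatives $\chi'$ are dense among the functions of integral zero in $L^1(\mathbb R)$. Countable subfamilies suffice in both cases. If $\varphi$ vanished almost everywhere for every $\psi$, then $F$ would be independent of $s$. So we can fix $\psi$ for which it does not vanish.

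Since $\beta$ preserves $m$,
$$\varphi(gy)=\int F_y\cdot(\psi\circ\beta_g)\,dm.$$
Given $y$, choose $|\zeta_g|=1$ with $\zeta_g\varphi(gy)=|\varphi(gy)|$, and apply Lemma 1. ∎

Let $L\ge1$. A set is *$L$-separated* if its distinct points are at distance greater than $L$. We call $S\subset H$ *$L$-thin* if, for every $r\ge1$, each $L$-separated subset of $S$ of diameter at most $r$ has at most $Lr$ points. An $L$-thin set is $L'$-thin for all $L'\ge L$.

The next lemma uses the classical equilibrium measure and Vitali covering arguments, followed by an induction on scales.

**Lemma 3.** *For every $\delta>0$ there is $L$ with the following property. If $S\subset H$ and $r(\eta)I(\eta)\ge\delta$ for all finitely supported probability measures $\eta$ on $S$, then $S$ is $L$-thin.*

*Proof.* Assume $\delta\le1$ and put $K=256/\delta$. Let $E\subset S$ be finite and nonempty, of diameter at most $r$, where $r\ge1$. We first show that $E$ is a union of sets of diameters at most $r_i$, where
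$$r_i\ge1,\qquad\sum_ir_i^2\le Kr.\tag{3}$$

Let $\eta$ minimize $I$ among probability measures on $E$, and let $a\in E$. Differentiating $I$ along the segment from $\eta$ to the point mass at $a$ gives
$$\sum_b\eta(b)(1+\|a-b\|)^{-3}\ge I(\eta)\ge\delta/r.$$
The left side is at most $\sum_{j\ge0}8^{1-j}\eta(B(a,2^j))$, where balls are closed. If $\eta(B(a,2^j))<\delta4^j/(16r)$ held for all $j\ge0$, this sum would be less than $\delta/r$. Hence there is $\rho_a\ge1$ with
$$\rho_a^2\le\frac{16r}\delta\,\eta(B(a,\rho_a)).$$
Select disjoint balls $B(a_i,\rho_{a_i})$ greedily, in order of decreasing radius. The balls $B(a_i,2\rho_{a_i})$ cover $E$, and $r_i=4\rho_{a_i}$ satisfies (3).

Put $L=4K$. We claim that $|E|\le\min\{r^2,Kr\}$ whenever $E$ is also $L$-separated. If $r\le L$, then $|E|=1$. If $r>L$, then (3) gives $r_i\le\sqrt{Kr}\le r/2$. By induction on $\lceil\log_2r\rceil$,
$$|E|\le\sum_ir_i^2\le Kr\le r^2 .$$
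This proves the claim and the lemma. ∎

## 3. Thin orbits

**Proposition 4.** *Suppose that the orbit $\{c_g:g\in G\}$ is unbounded and $L$-thin for some $L$. Then at least one of the following holds.*

* *(a) $G$ has a finite-index exhaustion $(G_n)$ with $c$ bounded on every $G_n$.*
* *(b) There is $v\ne0$ in $H$ such that $\pi(G)v$ is finite.*

Step 2 below adapts the fact that graphs of linear growth have finitely many Busemann points; see Tointon and Yadin [TY].

*Proof.* For $R\ge L$, let $\Lambda_R$ be the subgroup generated by $G(R)$. These subgroups are open and increase to $G$.

Suppose first that $c$ is bounded on every $\Lambda_R$. If $g\Lambda_R\ne h\Lambda_R$, then $\|c_g-c_h\|=\|c_{g^{-1}h}\|>L$. Thinness therefore gives $[\Lambda_{R'}:\Lambda_R]<\infty$ for $R'\ge R$. Each $\Lambda_R$ is a proper subgroup because $c$ is unbounded. So (a) holds.

Otherwise, after enlarging $L$, we may assume that $c$ is unbounded on $\Lambda=\Lambda_L$. We prove (b).

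Write $ga$ for $\alpha_g(a)$, and let $O=\{c_g:g\in\Lambda\}$. Join two points of $O$ when their distance is at most $L$. This graph is connected, and $\Lambda$ acts transitively on it by automorphisms. Its graph metric $D$ satisfies $\|a-a'\|\le L\,D(a,a')$, so $D$ is unbounded. Thinness implies:

$(*)$ A subset of $O$ with mutual $D$-distances at least $2$ and $D$-diameter at most $n$, where $n\ge1$, has at most $L^2n$ points.

In particular, every $D$-ball is covered by finitely many $D$-balls of radius $1$.

**Step 1: a Busemann function.** For each $n$, choose a $D$-geodesic $\gamma_n$ of length $n$ starting at $0$. By the covering property, we can choose points $y_j\in O$ and nested infinite sets of integers $N_0\supset N_1\supset\cdots$ such that $D(\gamma_n(j),y_j)\le1$ for all $n\in N_j$. Then
$$\bigl|D(y_i,y_j)-|i-j|\bigr|\le2\quad\text{for all }i,j.$$
For $a\in O$, the integers $D(a,y_j)-j$ form a bounded sequence. For $j\ge i$ they satisfy $D(a,y_j)-j\le D(a,y_i)-i+2$. Put $b(a)=\liminf_j(D(a,y_j)-j)$. It follows that
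$$b(a)\le D(a,y_j)-j\le b(a)+2\quad\text{for all large }j.\tag{4}$$
The function $b$ is $1$-Lipschitz for $D$. It is unbounded, since $b(y_i)\le2-i$.

**Step 2: finitely many translates.** For $g\in\Lambda$, put $b_g(a)=b(g^{-1}a)$. Write $\operatorname{osc}=\sup-\inf$.

Suppose that $D(gy_i,hy_j)\le1$ for pairs $(i,j)$ with $\min(i,j)$ arbitrarily large. Given $a,a'\in O$, take such a pair with $i,j$ large. By (4), both $b_g(a)-b_h(a)$ and $b_g(a')-b_h(a')$ are within $3$ of $j-i$. Hence $\operatorname{osc}(b_g-b_h)\le6$.

Now let $g_1,\dots,g_p\in\Lambda$ satisfy $\operatorname{osc}(b_{g_k}-b_{g_l})>6$ for $k\ne l$. By the previous paragraph, for large $J$ the $pJ$ points
$$g_ky_{4j}\qquad(1\le k\le p,\ J\le j<2J)$$
have mutual $D$-distances at least $2$. Their $D$-diameter is at most $16J+O(1)$. Letting $J\to\infty$ in $(*)$ gives $p\le16L^2$. Choose such a family with $p$ maximal. Then every $g\in\Lambda$ satisfies $\operatorname{osc}(b_g-b_{g_k})\le6$ for some $k$.

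Let $\Lambda_0=\{g\in\Lambda:\operatorname{osc}(b_g-b)<\infty\}$. This is the stabilizer of the class of $b$ modulo bounded functions. That class has a finite orbit, so $\Lambda_0$ has finite index in $\Lambda$. Moreover,
$$K:=\sup_{g\in\Lambda_0}\operatorname{osc}(b_g-b)\le6+\max_{k:\,g_k\in\Lambda_0}\operatorname{osc}(b_{g_k}-b)<\infty.$$

**Step 3: an element with a separated orbit.** Define $q(g)=b(c_g)-b(0)$ for $g\in\Lambda_0$. Then
$$|q(gh)-q(g)-q(h)|=\bigl|(b_{g^{-1}}-b)(c_h)-(b_{g^{-1}}-b)(0)\bigr|\le K.$$
Since $\Lambda_0$ has finite index, all points of $O$ are within a bounded $D$-distance of $\{c_g:g\in\Lambda_0\}$. Thus $q$ is unbounded. Choose $g\in\Lambda_0$ with $|q(g)|\ge K+2$. For $n\ge1$,
$$D(0,c_{g^n})\ge|q(g^n)|\ge n|q(g)|-(n-1)K\ge2.$$
So the points $c_{g^n}$, $n\ge0$, have mutual Hilbert distances greater than $L$.

**Step 4: the drift has a finite orbit.** By the mean ergodic theorem, $c_{g^n}/n=\frac1n\sum_{i<n}\pi(g)^ic_g$ converges to some $v\in H$. Let $h_1,\dots,h_p\in G$ be such that the vectors $v_k=\pi(h_k)v$ are distinct. We have $c_{h_kg^n}=nv_k+o(n)$ and
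$$\|nv_k-n'v_l\|^2=(n-n')^2\|v\|^2+nn'\|v_k-v_l\|^2.$$
For large $N$, the $pN$ points $c_{h_kg^n}$ with $1\le k\le p$ and $N\le n<2N$ therefore have mutual distances greater than $L$. For equal $k$ this is Step 3, and for different $k$ it follows from the displayed identity.

These points form a set of diameter at most $4N\|v\|+o(N)$. Thinness of the whole orbit gives
$$p\le4L\|v\|.$$
The case $p=1$ shows that $v\ne0$. The general case shows that $\pi(G)v$ is finite. ∎

## 4. Proofs of Theorems A and B

*Proof of Theorem B.* Suppose that $\beta$ is not weakly mixing. Then there are an ergodic pmp action $G\curvearrowright Y$ and a nonconstant invariant $F\in L^\infty(Y\times Z)$. The action on $Y\times X$ is ergodic, so $F$ depends on the real coordinate.

Apply Proposition 2 and integrate (2) over $Y$. Since the measure on $Y$ is invariant,
$$0<\|\varphi\|_1\le C\bigl(r(\eta)I(\eta)\bigr)^{1/3}$$
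for every finitely supported probability measure $\eta$ on $G$. Every such measure on the orbit $\{a_g\}=\{c_g\}$ lifts to $G$. By Lemma 3, the orbit is thin. It is unbounded because $c$ is not a coboundary. Weak mixing of $\pi$ excludes alternative (b) of Proposition 4, so (a) holds. This is the main assertion.

A compactly generated group is not a strictly increasing union of open subgroups. This gives item 1.

For item 2, suppose that $(G_n)$ is an exhaustion as in (a). Then $G_1$ is noncompact, since otherwise every $G_n$ would be compact. As $\pi$ is mixing, $\alpha(G_1)$ has at most one fixed point. Each $\alpha(G_n)$ has a fixed point, so they all fix the same point. Thus $c$ is a coboundary, a contradiction.

For the converse, which extends [MV, Proposition 9.5], let $(G_n)$ be any finite-index exhaustion. Put
$$H=\bigoplus_{n\ge1}\ell^2_{\mathbb R}(G/G_n),\qquad c_g=\bigoplus_{n\ge1}d_n(\delta_{gG_n}-\delta_{G_n}),\qquad d_n=2^n[G_{n+1}:G_1].$$
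The permutation representation on $H$ is weakly mixing because every $G/G_n$ is infinite. Each $c_g$ has finitely many nonzero components. The cocycle $c$ vanishes on $G_1$, so it is locally constant. It satisfies $\|c_g\|\ge d_n$ on $G_{n+1}\setminus G_n$, so it is unbounded.

The set $X\times[0,1]$ is $\beta(G_1)$-invariant. Hence
$$\Phi=\sum_{g\in G_1\backslash G}1_{X\times[0,1]}\circ\beta_g$$
is a well-defined invariant function, and $\Phi\ge1$ on $X\times[0,1]$. For $s\notin[0,1]$, the bound on the Gaussian density gives
$$\int\Phi(x,s)\,d\mu(x)\le\sum_{n\ge1}\frac{[G_{n+1}:G_1]}{\sqrt{2\pi}\,d_n}<1.$$
So $\Phi$ is not constant, and $\beta$ is not ergodic. ∎

*Proof of Theorem A.* Write $T=\hat\pi(1)$, where $\pi$ is a weakly mixing representation of $\mathbb Z$, and write $f=\langle\cdot,\xi\rangle$. Let $c$ be the cocycle with $c_{-1}=\xi$. Then $\beta_1=T_f$. If $c_n=\zeta-\pi(n)\zeta$ for some $\zeta\in H$, then $f(x)=\langle x,\zeta\rangle-\langle Tx,\zeta\rangle$ is a coboundary. Otherwise Theorem B(1) applies. ∎

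## 5. Proof of Theorem C

### Part 1

Let $\alpha$ be proper. Suppose that an invariant $F\in L^\infty(Y_0\times M_t)$ depends on the real coordinate. Choose $u>t$ and $v>0$ with
$$\tau:=\sqrt{u^2+v^2}<t_{\rm diss}.$$
We show that $\hat\alpha^\tau$ is not recurrent, contradicting (R1).

Let $\lambda$ be a right Haar measure on $G$. Let $W=Y_0\times X$, with product probability measure $P$ and with $G$ acting on $X$ by $\hat\alpha^u$. For $w=(y_0,x)$, put $\ell(g,w)=\log\omega_u(g,x)$. This is the logarithm of the Radon–Nikodym cocycle of $W$. Its Maharam extension is $Y=W\times\mathbb R=Y_0\times M_u$.

**Step 1: a set with thin return sets.** We use the rotation trick of [AIM], which [MV] also use to relate Maharam extensions and skew products. Put $\rho=t/u$ and $\rho'=\sqrt{1-\rho^2}$. Define
$$Q:M_u\times Z\to M_t,\qquad Q\bigl((x_1,s_1),(x_2,s_2)\bigr)=(\rho x_1+\rho'x_2,\ \rho^2s_1+t\rho's_2).$$
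The map $Q$ sends the product measure class to the measure class of $M_t$. It is equivariant, because $\rho u=t$ and, by (1),
$$\log\omega_t(g,\rho x_1+\rho'x_2)=\rho^2\log\omega_u(g,x_1)+t\rho'\langle x_2,a_g\rangle.$$
So $F\circ(\mathrm{id}\times Q)$ is an invariant function on $Y\times Z$ that depends on $s_2$.

Take $\varphi$ from Proposition 2. Choose $\varepsilon>0$ such that $B=\{|\varphi|>\varepsilon\}\subset Y$ is nonnull. For each $y$, apply (2) to the measures supported on $\{g:gy\in B\}$. Lemma 3 gives a single $L$ such that all the sets
$$\{a_g:gy\in B\},\qquad y\in Y,$$
are $L$-thin.

Let $r\ge1$. The part of such a set in the ball of radius $r$ about $0$ is covered by at most $2Lr$ balls of the form $B(a_h,L)$. The set $\{g:\|a_g-a_h\|\le L\}$ equals $G(L)h$, and has measure $\lambda(G(L))<\infty$ by properness. Therefore
$$\lambda\{g\in G(r):gy\in B\}\le C_1r\qquad(y\in Y,\ r\ge1).\tag{5}$$

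**Step 2: returns with bounded Radon–Nikodym derivative.** Choose $N\ge1$, $\kappa>0$ and a nonnull set $A\subset W$ such that
$$\mathrm{Leb}\{s\in[-N,N]:(w,s)\in B\}\ge\kappa\quad\text{for all }w\in A.$$
For $J\ge1$, put
$$E_{g,J}=\{w\in W:gw\in A,\ |\ell(g,w)|\le J\}.$$
If $w\in E_{g,J}$, then $(gw,s+\ell(g,w))\in B$ for a set of $s\in[-N-J,N+J]$ of measure at least $\kappa$. Integrating (5) over $y\in W\times[-N-J,N+J]$ with respect to $P\times\mathrm{Leb}$ gives
$$\int_{G(r)}P(E_{g,J})\,d\lambda(g)\le C_2\,rJ\qquad(r,J\ge1).\tag{6}$$

**Step 3: all returns to $A$.** We claim that
$$\int_{G(r)}P(g^{-1}A)\,d\lambda(g)=O(r^4)\qquad(r\to\infty).\tag{7}$$
The variables $\ell(g,\cdot)$ and $\ell(g^{-1},\cdot)$ are Gaussian, with mean $-u^2\|c_g\|^2/2$ and variance $u^2\|c_g\|^2$. So there is $K\ge1$ such that, for all $r\ge1$ and $g\in G(r)$, the set
$$A'=\{w\in A:|\ell(g^{-1},w)|\le Kr^2\}$$
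has measure at least $P(A)/2$. The cocycle identity gives $E_{g,Kr^2}=g^{-1}A'$, and hence
$$P(E_{g,Kr^2})=\int_{A'}e^{\ell(g^{-1},w)}\,dP(w)\ge\tfrac12P(A)\,e^{-Kr^2}.$$
Now (6), with $J=Kr^2$, yields the volume bound
$$\lambda(G(r))\le C_3\,r^3e^{Kr^2}.$$
For $r\ge\max(1,u^2)$ and $g\in G(r)$, the Gaussian tail bound gives
$$P\bigl(|\ell(g,\cdot)|>r^3\bigr)\le2e^{-r^4/(8u^2)}.$$
Using (6) again, with $J=r^3$, we obtain
$$\int_{G(r)}P(g^{-1}A)\,d\lambda(g)\le C_2r^4+2C_3\,r^3e^{Kr^2-r^4/(8u^2)}.$$
This proves (7).

**Step 4: failure of recurrence.** Let $G$ act on $W\times X$, using $\hat\alpha^v$ on the new copy of $X$. For $z=(w,x)$, define a function on $G$ by
$$f_z(g)=1_A(gw)\,\omega_v(g,x)^{1/2}.$$
By (1),
$$\int\|f_z\|_{L^1(\lambda)}\,d(P\times\mu)(z)=\int_GP(g^{-1}A)\,e^{-v^2\|c_g\|^2/8}\,d\lambda(g).$$
This integral is positive, and it is finite by (7). Put $p_z=f_z/\|f_z\|_1$, with $p_z=0$ when the norm vanishes.

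The cocycle identity gives $f_{hz}(g)=\omega_v(h,x)^{-1/2}f_z(gh)$. Since $\lambda$ is right invariant, for each $h$ we have
$$p_{hz}(g)=p_z(gh)\quad\text{for almost every }(z,g).$$

The measure preserving map
$$(x_1,x_2)\mapsto\tau^{-1}(ux_1+vx_2,\ vx_1-ux_2)$$
conjugates $\hat\alpha^u\times\hat\alpha^v$ to $\hat\alpha^\tau\times\hat\pi$. Thus $W\times X$ is the product of $\hat\alpha^\tau$ with a pmp action. Integrate $p_z$ over the pmp factor. This gives nonnegative functions $q_x\in L^1(G,\lambda)$, nonzero for a nonnull set of $x\in X$, such that for each $h$,
$$q_{\hat\alpha^\tau_hx}(g)=q_x(gh)\quad\text{for almost every }(x,g).$$

Choose a compact set $\Omega\subset G$ for which
$$E=\Bigl\{x\in X:\int_\Omega q_x\,d\lambda>\tfrac12\|q_x\|_1\Bigr\}$$
is nonnull. If $\hat\alpha^\tau_hE\cap E$ is nonnull, then for some $x$ both $\Omega$ and $\Omega h$ carry more than half the mass of $q_x$. They therefore intersect, so $h$ lies in the compact set $\Omega^{-1}\Omega$. Hence $\hat\alpha^\tau$ is not recurrent. This contradiction proves part 1.

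### Part 2

Suppose first that $\alpha$ is proper, and let $G\curvearrowright Y_0$ be an ergodic pmp action. By part 1, an invariant function on $Y_0\times M_t$ comes from an invariant function on $Y_0\times X$. That function is constant by (R2). So $M_t$ is weakly mixing.

If $\alpha$ is not proper, there is a sequence $g_n\to\infty$ with $\sup_n\|c_{g_n}\|<\infty$. Since $\pi$ is mixing, $\pi(g_n)\to0$ weakly, and (R3) applies. ∎
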